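\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Mott Plateaus and Continuity of the Density\\ in the Bose--Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bose--Hubbard model is the standard model of interacting bosons on a lattice. In the phase diagram predicted by Fisher, Weichman, Grinstein and Fisher (1989), its ground state density is a continuous function of the chemical potential that is constant only on ``Mott plateaus'' of integer height. Rigorous support for this picture has come from perturbative and limiting regimes. We address two questions: i) Can there be a plateau at a non-integer density? ii) Can the density jump?

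We prove that the answer to both is no, in every dimension and for every strength of the repulsion. We also show that throughout the interior of a plateau the ground state is unique and gapped and its Green function decays exponentially, while at all other chemical potentials the Green function obeys a power-law lower bound.

Our starting point is an idea that Kleer (2021) used for sampling in congestion games: the Gibbs weights of a convex congestion potential form a strongly log-concave polynomial. We show that this property survives quantum hopping, so that every ground state of the model is such a polynomial.
\end{abstract}

\section{Introduction}
The Bose--Hubbard model describes bosons that hop between the sites of a lattice and repel each other when they share a site. Let $\Lambda=\Z_{L_1}\times\dots\times\Z_{L_d}$ be a discrete torus with $V$ sites, whose side lengths lie between $L\ge3$ and $2L$. For a \emph{repulsion} $U>0$, the Hamiltonian is
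\begin{equation}\label{eq:H}
H=-\sum_{x\sim y}a_x^\dagger a_y+\frac U2\sum_x n_x(n_x-1).
\end{equation}
The first sum is over ordered pairs of neighbours. The operators $a_x^\dagger$ and $a_x$ create and annihilate a boson at $x$, and $n_x=a_x^\dagger a_x$. We write $E(N)$ for the lowest energy with $N$ particles.

At \emph{chemical potential} $\mu$ the system chooses the $N$ that minimizes $E(N)-\mu N$. This leads to the concave functions
$$
e_\Lambda(\mu)=\frac1V\min_{N\ge0}\big(E(N)-\mu N\big),\qquad e(\mu)=\lim_{L\to\infty}e_\Lambda(\mu).
$$
The \emph{density} is the non-decreasing function $\rho(\mu)=-e'(\mu)$. A \emph{plateau} is a maximal open interval on which $e$ is affine. On a plateau the system is incompressible, and for $\rho>0$ it is called a \emph{Mott insulator}. A jump of $\rho$ is a first-order phase transition, at which phases of different densities coexist.

Fisher, Weichman, Grinstein and Fisher \cite{FWGF} predicted the phase diagram of \eqref{eq:H}. It consists of Mott insulators of integer density, surrounded by a compressible phase in which the density varies continuously. This picture is the basis for interpreting experiments with atoms in optical lattices \cite{Greiner}. It does not follow from general principles, since both of its features fail in closely related models.

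\begin{example}\label{ex}
Remove the hopping term from \eqref{eq:H}. Then $\rho$ jumps from $k$ to $k+1$ at $\mu=kU$, for every integer $k\ge0$. Now take $d=1$ and also add a repulsion $U\sum_xn_xn_{x+1}$ between neighbours. For $0<\mu<U$ it is optimal to put one particle on every second site, so there is a plateau at density $1/2$.
\end{example}

Hopping need not remove these effects. Simulations of hard-core bosons on the square lattice with a strong repulsion between neighbours show both a plateau at density $1/2$ and a jump \cite{BS}. This raises the first question.
\begin{center}
\textit{Does every plateau of the Bose--Hubbard model have integer density?}
\end{center}
Theorems of Lieb--Schultz--Mattis type \cite{LSM,Oshikawa,Hastings} do not answer it. They say that an insulator at non-integer density must have several states of almost minimal energy, as the crystal in Example \ref{ex} does. Such crystals, of any period, are exactly what has to be excluded, along with topologically ordered insulators. The second question concerns the other feature of the phase diagram.
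\begin{center}
\textit{Is the density a continuous function of the chemical potential?}
\end{center}
We want answers for \emph{all} $U$ and $\mu$, so there is no small parameter in which to expand.

\subsection{Our contributions and techniques}
Our main result answers both questions affirmatively.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $U>0$.
\begin{enumerate}[(a)]
\item The density on every plateau is an integer.
\item The function $e$ is differentiable on $\R$, so the density $\rho$ is continuous.
\end{enumerate}
\end{theorem}

Thus every positive non-integer density is attained at exactly one chemical potential. On the way to part (a) we show that the usual descriptions of a Mott insulator agree all the way up to its boundary. The formal statement is Theorem \ref{thm:sharp}.

\begin{theorem}[Informal]\label{thm:informal}
On a plateau, the ground state on a large torus is unique, its spectral gap tends to the distance from $\mu$ to the nearest end of the plateau, and its Green function decays exponentially in space and imaginary time. At every other $\mu$, the Green function decays no faster than the inverse $2d$-th power of the space-time distance.
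\end{theorem}

The main idea comes from Kleer's work on congestion games \cite{Kleer}. He observed that if Rosenthal's potential $\Phi$ of a game is M-convex, then results of Br\"and\'en and Huh \cite{BH} make
\begin{equation}\label{eq:kleer}
\sum_{|\alpha|=N}\frac{N!}{\alpha!}\,e^{-s\Phi(\alpha)}z^\alpha
\end{equation}
a strongly log-concave polynomial for every $s\ge0$. He used this to sample from the Gibbs distribution at any temperature. The interaction in \eqref{eq:H} is such a potential: the sites are the resources, and the $k$-th particle on a site pays $U(k-1)$. Bosonic states are polynomials, and \eqref{eq:kleer} is the result of applying $e^{-s\Phi}$ to the free ground state $(\sum_xz_x)^N$. Hopping acts by a non-negative linear change of variables, which also preserves strong log-concavity. Hence so does $e^{-sH}$, whatever the value of $U$.

From this we derive an inequality for four-point functions in Section \ref{sec:approach}. A first consequence is that, with $E^*(N)$ the second lowest energy with $N$ particles,
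\begin{equation}\label{eq:interlace}
E(N)\ \le\ \frac{E(N-1)+E(N+1)}2\ \le\ E^*(N).
\end{equation}
So an energy cost for adding and removing particles forces a spectral gap at fixed particle number, which a crystal does not have. A plateau, however, determines energies only up to an error $o(V)$. In Section \ref{sec:plateaus} we use the four-point inequality to remove this error, and then once more to prove integrality. Part (b) of Theorem \ref{thm:main} is a strict, macroscopic form of the first inequality in \eqref{eq:interlace}. We prove it in Section \ref{sec:cont} by a separate argument with two copies of the system.

The prediction in \cite{FWGF} also says that the compressible phase is a superfluid. We do not prove this. In particular, we leave open whether there is Bose--Einstein condensation at all non-integer densities when $d\ge2$.

\subsection{Further related work}
The closest earlier result is that of Fern\'andez, Fr\"ohlich and Ueltschi \cite{FFU}, who establish a Mott phase and estimate its boundary when the hopping is small. Reflection positivity gives condensation for hard-core bosons at half filling \cite{KLS}, and a transition to an insulator in a staggered potential \cite{ALSSY}. Other results concern the complete graph \cite{BD}, the limit of large coordination number \cite{FPP} and the dilute limit \cite{MNW}. Condensation was recently proved for the dilute continuum gas \cite{OpenAI}. We know of no earlier proof of either part of Theorem \ref{thm:main} for all $U$ and $\mu$, even for $d=1$.

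Borcea, Br\"and\'en and Liggett \cite{BBL} used the product formula to show that the symmetric exclusion process preserves stable polynomials, and Lemma \ref{lem:preserve} follows the same pattern. Chen and Liu \cite{CL} apply log-concave polynomials, building on \cite{ALOV}, to obtain algorithms for quantum spin systems; see \cite{RTPZ,Yang} for fermions. Our use of these polynomials is structural rather than algorithmic. Several classical ideas from statistical mechanics enter the proofs, and we credit them where they are used.

\section{Preliminaries}\label{sec:pre}
For $\alpha\in\Z_{\ge0}^n$ we write $|\alpha|=\sum_i\alpha_i$, $\alpha!=\prod_i\alpha_i!$ and $z^\alpha=\prod_iz_i^{\alpha_i}$. The $x$-th unit vector is $\mathbf e_x$. Distances on $\Lambda$ are $\ell^\infty$-distances, and $B_r(x)$ is the closed ball of radius $r$ around $x$. The symbol $a_x^\#$ stands for $a_x$ or $a_x^\dagger$.

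\subsection{The Bose--Hubbard model}
We represent states by polynomials in variables $(z_x)_{x\in\Lambda}$. Distinct monomials are orthogonal, and $\ip{z^\alpha}{z^\alpha}=\alpha!$. Then $a_x^\dagger$ is multiplication by $z_x$ and $a_x=\partial/\partial z_x$. The states with $N$ particles are the homogeneous polynomials of degree $N$. The interaction multiplies $z^\alpha$ by
$$
\Phi(\alpha)=\frac U2\sum_x\alpha_x(\alpha_x-1).
$$
Two configurations $\alpha,\beta$ are \emph{adjacent} if they differ by one particle moving to a neighbouring site. The off-diagonal entries of $H$ are negative on adjacent pairs and zero otherwise. By the Perron--Frobenius theorem, $E(N)$ is a simple eigenvalue in degree $N$. Its normalized eigenvector $\psi_N$ has positive coefficients and is translation invariant.

The limit $e(\mu)$ exists, independently of the shapes of the tori, by the usual argument of cutting $\Lambda$ into boxes.\footnote{Deleting a bond changes the ground state energy by $O(1)$, because the density bound at the start of Appendix \ref{app:moments} holds on every subgraph of $\Lambda$.} By concavity the convergence is locally uniform.

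Given $\mu$, let $N$ be any minimizer of $E(N)-\mu N$, and put
$$
\psi=\psi_N,\qquad \hat N=\sum_xn_x,\qquad K=H-\mu\hat N-Ve_\Lambda(\mu).
$$
Then $K\ge0$ and $K\psi=0$. We let $\mu$ range over a compact interval $I$. Positive constants $c,C$ may depend on $d$, $U$, $I$ and their subscripts, but not on $\Lambda$, $\mu$ or the choice of $N$. The notation $o(1)$ refers to $L\to\infty$ and is uniform in the same sense.

For creation and annihilation operators $O_i$ at times $s_1\ge\dots\ge s_n$, the \emph{time-ordered expectation} is
$$
\langle O_1(s_1)\cdots O_n(s_n)\rangle=\ip{\psi}{O_1e^{-(s_1-s_2)K}O_2\cdots e^{-(s_{n-1}-s_n)K}O_n\psi}.
$$
Operators listed in another order are first sorted by time, with annihilation operators to the right in case of ties. For space-time points $p=(x,s)$ and $q=(y,t)$ we write $a^\dagger(p)=a_x^\dagger(s)$, $a(q)=a_y(t)$ and $|p-q|=\max\{\mathrm{dist}(x,y),|s-t|\}$. The \emph{Green function} and its tail are
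$$
G(p,q)=\langle a^\dagger(p)a(q)\rangle\ge0,\qquad G_R=\sup_{|p-q|\ge R}G(p,q).
$$

\subsection{Strongly log-concave polynomials}
A homogeneous polynomial with non-negative coefficients is \emph{strongly log-concave (SLC)} if it and all its iterated partial derivatives are zero or log-concave on the positive orthant. These are the Lorentzian polynomials of \cite{BH}. We need the following facts.

\begin{proposition}[Br\"and\'en and Huh {\cite[Sections 2 and 3]{BH}}]\label{prop:BH}\
\begin{enumerate}[(i)]
\item SLC polynomials are closed under products, partial derivatives, linear substitutions with non-negative coefficients, and limits in a fixed degree.
\item The Hessian of a quadratic SLC polynomial has at most one positive eigenvalue.
\item If $\nu$ is M-concave, then $\sum_\alpha e^{\nu(\alpha)}w^\alpha/\alpha!$ is SLC.
\item Let $T$ be a degree-preserving linear map on the polynomials of degree at most $\kappa_i$ in each $w_i$. If its symbol $\sum_{0\le\alpha\le\kappa}\frac{\kappa!}{\alpha!(\kappa-\alpha)!}T(w^\alpha)u^{\kappa-\alpha}$ is SLC, then $T$ maps SLC polynomials to SLC polynomials.
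\end{enumerate}
\end{proposition}

We use (iii) only in two variables. There, a function on $\{(j,k-j):0\le j\le k\}$ with values in $\R\cup\{-\infty\}$ is M-concave precisely when it is concave in $j$.

\subsection{Locality}
Call an operator $A$ \emph{$r$-local at $x$} if it acts only on the sites of $B_r(x)$ and satisfies $A=Q_rAQ_r$. Here $Q_r$ projects on the configurations with at most $\lceil\sqrt r\rceil$ particles on each site of $B_r(x)$. For a smooth, compactly supported $f:\R\to\R$, put $\|f\|_{(k)}=\int|f|+\int|f^{(4k+2)}|$.

\begin{proposition}\label{prop:local}
Let $k,r\ge1$ be integers and $L\ge2r+4$.
\begin{enumerate}[(i)]
\item We have $\|(1+K)^ka_x^\#\psi\|\le C_k$. In particular, $N\le CV$ and $G\le C$.
\item If $A$ is $r$-local, then $\|KA\psi\|\le Cr^{d+1}\|A\|$.
\item For every $f$ as above there is an operator $A_f$, $r$-local at $x$, that adds one particle and satisfies $\|A_f\|\le C_kr\|f\|_{(k)}$ and
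$$
\|A_f\psi-f(K)a_x^\dagger\psi\|+\|A_f^\dagger\psi-f(-K)a_x\psi\|\le C_kr^{-k}\|f\|_{(k)}.
$$
\end{enumerate}
\end{proposition}

Such statements are standard for spin systems. The unbounded occupation numbers require some care, and we give the proof in Appendix \ref{app}.

\section{General approach}\label{sec:approach}
In this section we show that the imaginary-time dynamics preserves strong log-concavity. We then read off an inequality from a quadratic polynomial in four auxiliary variables.

\begin{lemma}\label{lem:preserve}
The following operations map SLC polynomials in $z$ and any auxiliary variables to SLC polynomials:
\begin{enumerate}[(i)]
\item $e^{-sH}$ and $e^{-sK}$, for $s\ge0$;
\item $a_x^\dagger+y$ and $1+ya_x$, where $y$ is a new variable;
\item taking the inner product, in the variables $z$, with a monomial or with some $\psi_N$.
\end{enumerate}
Moreover, every $\psi_N$ is SLC.
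\end{lemma}

\begin{proof}
Let $v_i:\Z_{\ge0}\to\R\cup\{\infty\}$ be convex, and consider the map $w^\alpha\mapsto e^{-\sum_iv_i(\alpha_i)}w^\alpha$. Its symbol is
$$
\kappa!\prod_i\ \sum_{j=0}^{\kappa_i}\frac{e^{-v_i(j)}}{j!\,(\kappa_i-j)!}\,w_i^ju_i^{\kappa_i-j},
$$
which is SLC by Proposition \ref{prop:BH}(i) and (iii). So this map preserves SLC polynomials. Two special cases are $e^{-s\Phi}$, and deleting all terms of degree at least two in one variable.

The operator $\exp(s\sum_{x\sim y}a_x^\dagger a_y)$ is the substitution $z\mapsto e^{s\mathsf T}z$, where $\mathsf T$ is the adjacency matrix of $\Lambda$. Likewise, $e^{s\mu\hat N}$ is the substitution $z\mapsto e^{s\mu}z$. Both have non-negative coefficients, so (i) follows from the Lie product formula.

In (ii), the first operation is multiplication by $z_x+y$. The second is the substitution $z_x\mapsto z_x+y$, followed by deleting the terms of degree at least two in $y$.

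The inner product with $z^\beta$ amounts to applying $\partial^\beta$ and setting $z=0$. Finally, if $|\beta|=N$, then $e^{-s(H-E(N))}z^\beta$ tends to a positive multiple of $\psi_N$ as $s\to\infty$. Together with (i), this gives both claims about $\psi_N$.
\end{proof}

\subsection{A four-point inequality}
Let $\varphi$ be a monomial or some $\psi_N$. Consider a product of operators $e^{-sH}$ or $e^{-sK}$ with $s\ge0$, two creation operators labelled $1,2$, and two annihilation operators labelled $3,4$, in any order. For $S\subseteq\{1,2,3,4\}$, let $W_S$ be this product with the labelled operators outside $S$ left out. Put $[S]=\ip{\varphi}{W_S\varphi}$.

\begin{lemma}\label{lem:four}
Each of the three numbers
$$
\sqrt{[\emptyset][1234]},\qquad\sqrt{[13][24]},\qquad\sqrt{[14][23]}
$$
is at most the sum of the other two.
\end{lemma}

\begin{proof}
Replace the creation operator labelled $i$ by $a^\dagger+y_i$, and the annihilation operator labelled $j$ by $1+y_ja$. Apply the product to $\varphi$ and take the inner product with $\varphi$. Only terms that conserve the particle number remain. By Lemma \ref{lem:preserve}, the result
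$$
[\emptyset]y_1y_2+[1234]y_3y_4+[13]y_2y_3+[24]y_1y_4+[14]y_2y_4+[23]y_1y_3
$$
is SLC. Its $4\times4$ Hessian has trace zero and at most one positive eigenvalue, so its determinant is at most zero. If $t_1,t_2,t_3$ are the three numbers in the statement, this determinant equals
$$
-(t_1+t_2+t_3)(-t_1+t_2+t_3)(t_1-t_2+t_3)(t_1+t_2-t_3).
$$
It would be positive if one $t_i$ exceeded the sum of the other two.\footnote{This constraint on quadratics in four variables is known; for stable polynomials see \cite{Branden}.}
\end{proof}

\begin{corollary}\label{cor:cov}
For sites $u,v$, a time $\sigma$ and space-time points $p,q$, put $Z=G(p,(v,\sigma))\,G((u,\sigma),q)$. Then
$$
\big|\langle a_u^\dagger(\sigma)a_v(\sigma)a^\dagger(p)a(q)\rangle-\ip{\psi}{a_u^\dagger a_v\psi}\,G(p,q)\big|\le Z+C\sqrt{G(p,q)Z}.
$$
\end{corollary}

\begin{proof}
Write the left-hand side as $|X-Y|$. Lemma \ref{lem:four} with $\varphi=\psi$ gives $|\sqrt X-\sqrt Y|\le\sqrt Z$, so $|X-Y|\le Z+2\sqrt{YZ}$. Moreover, $Y\le CG(p,q)$ by Proposition \ref{prop:local}(i).
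\end{proof}

\subsection{Interlacing of energies}
Recall that $E^*(N)$ is the second lowest eigenvalue of $H$ in degree $N$.

\begin{theorem}\label{thm:interlace}
The inequalities \eqref{eq:interlace} hold for every $N\ge1$.
\end{theorem}

\begin{proof}
Let $\varphi_0=\psi_N,\varphi_1,\dots$ be a real orthonormal eigenbasis in degree $N$, ordered by energy, and write $\varphi_j(\alpha)=\ip{z^\alpha}{\varphi_j}$. The ratio $\varphi_1/\varphi_0$ is not constant, so it differs on two adjacent configurations $\alpha=\gamma+\mathbf e_x$ and $\beta=\gamma+\mathbf e_y$. Put $\gamma'=\gamma+\mathbf e_x+\mathbf e_y$, and let $k(\cdot,\cdot)$ be the kernel $k(\alpha,\beta)=\ip{z^\alpha}{e^{-sH}z^\beta}$.

Apply Lemma \ref{lem:four} to $\varphi=z^\gamma$ and the product $a_xa_ye^{-sH}a_x^\dagger a_y^\dagger$. The three numbers are
$$
t_1=\sqrt{k(\gamma,\gamma)k(\gamma',\gamma')},\qquad t_2=\sqrt{k(\alpha,\alpha)k(\beta,\beta)},\qquad t_3=k(\alpha,\beta).
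$$
Let $s\to\infty$ with everything else fixed. Then $t_1=\Theta(e^{-s(E(N-1)+E(N+1))/2})$, while $t_2$ and $t_3$ are $\Theta(e^{-sE(N)})$. So $t_1\le t_2+t_3$ gives the first inequality.

For the second, expand $k$ in the eigenbasis and keep one term of Lagrange's identity:
$$
t_2^2-t_3^2\ \ge\ e^{-s(E(N)+E^*(N))}\big(\varphi_0(\alpha)\varphi_1(\beta)-\varphi_0(\beta)\varphi_1(\alpha)\big)^2.
$$
The last factor is non-zero. Hence $t_1\ge t_2-t_3=\Omega(e^{-sE^*(N)})$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:interlace} does not use translation invariance. It applies to every connected graph with at least two sites, with positive hopping amplitudes and an arbitrary real-valued convex function of $n_x$ on each site.
\end{remark}

\section{Plateaus}\label{sec:plateaus}
In this section we prove Theorem \ref{thm:main}(a). We first establish the formal version of Theorem \ref{thm:informal}.

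\begin{theorem}\label{thm:sharp}
Let $d\ge1$, $U>0$ and $\mu\in\R$. There are $c,C>0$ for which the following holds.
\begin{enumerate}[(i)]
\item If $\mu$ lies in a plateau $(\mu_-,\mu_+)$, then for all large $L$ the ground state of $K$ is unique, and $G(p,q)\le Ce^{-c|p-q|}$ for all $p,q$. The spectral gap of $K$ tends to $\min\{\mu-\mu_-,\mu_+-\mu\}$.
\item If $\mu$ lies in no plateau, then $\liminf_{L\to\infty}G_R\ge cR^{-2d}$ for every integer $R\ge1$.
\end{enumerate}
\end{theorem}

\subsection{Decay at fixed scales}
In this subsection $I$ is contained in a plateau. Fix $\delta\in(0,1]$ such that $I+[-3\delta,3\delta]$ is still contained in it. We first show that adding or removing a particle locally costs energy. Otherwise one could do so at a positive density of places, as in the variational argument of \cite{BKR}.

\begin{lemma}\label{lem:weight}
We have $\|\one_{[0,\delta]}(K)\,a_x^\#\psi\|=o(1)$.
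\end{lemma}

\begin{proof}
We treat $a_x^\dagger$. Since $-N/V$ is a supergradient of $e_\Lambda$ at $\mu$, the ratio $N/V$ tends to the density of the plateau. Therefore
\begin{equation}\label{eq:almost}
K_+:=K-3\delta(\hat N-N)\ \ge\ V\big(e_\Lambda(\mu+3\delta)-e_\Lambda(\mu)\big)+3\delta N=-o(V).
\end{equation}
Fix a smooth $f$ that equals one on $[0,\delta]$ and is supported in $[-\delta,2\delta]$. Fix $r$, and let $A=A_f$ be as in Proposition \ref{prop:local}. For small $\theta>0$ put $S=(1-\theta A^\dagger A)^{1/2}$. The operators $\sqrt\theta A$ and $S$ are the Kraus operators of a quantum channel on $B_r(x)$.

Apply this channel to $\psi$. The expectation of $K_+$ changes from zero to
$$
\Delta=\theta\ip{A\psi}{(K-3\delta)A\psi}+\ip{(S-1)\psi}{K(S-1)\psi}.
$$
The last term is at most $C_r\theta^2$ by Proposition \ref{prop:local}(ii), because $S-1$ is $r$-local.

Now apply translates of the channel in at least $cV/r^d$ balls at mutual distance at least two. Each term of $K_+$ meets at most one ball, and $\psi$ is translation invariant. So the expectation of $K_+$ becomes $\Delta$ times the number of balls, and \eqref{eq:almost} gives $\Delta\ge-o(1)$. Letting first $L\to\infty$ and then $\theta\to0$, we find
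$$
\ip{A\psi}{(K-3\delta)A\psi}\ge-o(1).
$$
Put $\varphi=f(K)a_x^\dagger\psi$. By Proposition \ref{prop:local}, replacing $A\psi$ by $\varphi$ changes the left-hand side by at most $C_kr^{d+2-k}$. On the other hand, $\ip{\varphi}{(K-3\delta)\varphi}\le-\delta\|\varphi\|^2$ by the choice of $f$. Taking $k=d+3$ gives $\|\varphi\|^2\le C/r+o(1)$. As $r$ is arbitrary, the claim follows.

For $a_x$ we use $K+3\delta(\hat N-N)$ and $A=A_{\check f}^\dagger$, where $\check f(\lambda)=f(-\lambda)$.
\end{proof}

The next step is the filtering argument of Hastings and Koma \cite{HK}.

\begin{lemma}\label{lem:poly}
For fixed integers $k\ge1$ and $R\ge2$, we have $G_R\le C_kR^{-k}+o(1)$.
\end{lemma}

\begin{proof}
Let $p=(x,s)$ and $q=(y,t)$ with $|p-q|\ge R$, and put $\tau=|t-s|$. If $\tau\ge R$, then Lemma \ref{lem:weight} gives $G(p,q)\le Ce^{-\delta R}+o(1)$.

Otherwise $\mathrm{dist}(x,y)\ge R$. Let $f(\lambda)=\chi(\lambda)e^{-\tau\lambda}$, where $\chi$ is a smooth cutoff that equals one on $[\delta,R]$, is supported in $[\delta/2,R+1]$, and has derivatives bounded independently of $R$. Then $\|f\|_{(k+1)}\le C_kR$, uniformly in $\tau\ge0$. By Lemma \ref{lem:weight} and Proposition \ref{prop:local}(i),
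$$
\|(e^{-\tau K}-f(K))a_x^\#\psi\|\le o(1)+C_kR^{-k}.
$$
Suppose $t>s$, and take $A_f$ to be $(R-1)$-local at $x$. It commutes with $a_y$. Up to errors $o(1)+C_kR^{-k}$, Proposition \ref{prop:local}(iii) gives
$$
G(p,q)\approx\ip{\psi}{a_yA_f\psi}=\ip{A_f^\dagger\psi}{a_y\psi}\approx\ip{f(-K)a_x\psi}{a_y\psi}.
$$
The last expression vanishes, since $f$ is supported in $(0,\infty)$ and $K\ge0$. If $t\le s$, we argue in the same way with $A_{\check f}^\dagger$ at $y$.
\end{proof}

\subsection{Exponential decay}
The error $o(1)$ in Lemma \ref{lem:poly} does not decay with the distance, so the lemma gives no gap on a finite torus. We remove this error with an inequality of Simon's type \cite{Simon}. As in \cite{AS}, it comes from a local conservation law. Here $I$ is any compact interval.

\begin{lemma}\label{lem:simon}
There is a constant $C_0$ such that, for every integer $R\ge1$ with $L\ge2R+4$ and all $p,q$ with $|p-q|>R+1$,
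$$
G(p,q)\le C_0R^{2d}\,G_R\sup_{|p'-p|\le R+1}G(p',q).
$$
\end{lemma}

\begin{proof}
Let $p=(x,s)$ and $N_B=\sum_{u\in B_R(x)}n_u$. For a linear combination $O$ of operators $a_u^\dagger a_v$, define
$$
\Gamma_\sigma(O)=\langle O(\sigma)a^\dagger(p)a(q)\rangle-\ip{\psi}{O\psi}\,G(p,q).
$$
Consider $\Gamma_\sigma(N_B)$ for $\sigma\in[s-R,s+R]$. At $\sigma=s$ it jumps by $G(p,q)$, since $[N_B,a_x^\dagger]=a_x^\dagger$. It has no other jump, because either the time of $q$ is outside this interval or the site of $q$ is outside $B_R(x)$. Away from the times of $p$ and $q$ its derivative is $\Gamma_\sigma([K,N_B])$, as $\ip{\psi}{[K,N_B]\psi}=0$. Hence
\begin{equation}\label{eq:ward}
G(p,q)=\Gamma_{s+R}(N_B)-\Gamma_{s-R}(N_B)-\int_{s-R}^{s+R}\Gamma_\sigma([K,N_B])\,d\sigma.
\end{equation}
The commutator $[K,N_B]$ is a signed sum of the $O(R^{d-1})$ hopping terms that cross the boundary of the ball. So the right-hand side of \eqref{eq:ward} is a combination of terms $\Gamma_\sigma(a_u^\dagger a_v)$ of total weight $O(R^d)$. In each of them, $(u,\sigma)$ and $(v,\sigma)$ are at distance between $R$ and $R+1$ from $p$.

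Put $Z=G_R\sup_{|p'-p|\le R+1}G(p',q)$. Corollary \ref{cor:cov} gives
$$
G(p,q)\le CR^d\big(Z+\sqrt{G(p,q)Z}\big)\le CR^dZ+\tfrac12G(p,q)+\tfrac12C^2R^{2d}Z,
$$
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $\Delta_+=E(N+1)-E(N)-\mu$ and $\Delta_-=\mu-E(N)+E(N-1)$, with $\Delta_-=\infty$ if $N=0$. Since $E$ is convex by Theorem \ref{thm:interlace}, the chemical potentials at which $N$ is a minimizer form the interval $[\mu-\Delta_-,\mu+\Delta_+]$. The function $e_\Lambda$ is affine there.

Suppose that, for some $R$ with $L\ge2R+4$,
\begin{equation}\label{eq:criterion}
C_0R^{2d}G_R\le\tfrac12.
\end{equation}
As $G$ is bounded, iterating Lemma \ref{lem:simon} gives $G(p,q)\le Ce^{-c_R|p-q|}$ with $c_R=(\log2)/(R+1)$. For $t>0$ we also have
$$
G((x,0),(x,t))\ge\ip{\psi_{N+1}}{a_x^\dagger\psi}^2e^{-t\Delta_+},
$$
and the inner product is positive. Letting $t\to\infty$ shows that $\Delta_+\ge c_R$. Similarly, $\Delta_-\ge c_R$.

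If \eqref{eq:criterion} holds for a fixed $R$ along a sequence of tori with $L\to\infty$, then $e$ is affine on $[\mu-c_R,\mu+c_R]$. This proves (ii).

For (i), let $I$ be any compact interval in the plateau that contains $\mu$. By Lemma \ref{lem:poly} with $k=2d+1$, there is an $R$ such that \eqref{eq:criterion} holds throughout $I$ for all large $L$. This gives the exponential decay. It also shows that the minimizer $N$ is unique at each point of $I$, so $I\subseteq[\mu-\Delta_-,\mu+\Delta_+]$. Since $I$ is arbitrary and the plateau is maximal, $\mu\pm\Delta_\pm\to\mu_\pm$.

By convexity, the lowest eigenvalue of $K$ in degrees other than $N$ is $\min\{\Delta_+,\Delta_-\}$. By the second inequality in \eqref{eq:interlace}, the non-zero eigenvalues in degree $N$ are at least $(\Delta_++\Delta_-)/2$. So the spectral gap equals $\min\{\Delta_+,\Delta_-\}$.
\end{proof}

\subsection{Integrality of the density}
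We finish with a version of the Lieb--Schultz--Mattis argument for positive ground states. The use of the charge modulo one is in the spirit of \cite{AGL}, and the choice of side lengths follows \cite{Oshikawa}.

In this subsection $H(\alpha,\beta)$ and $\psi(\alpha)$ denote entries in the orthonormal basis $z^\alpha/\sqrt{\alpha!}$ of degree $N$. For $j\in\Z_{L_1}$, \emph{layer $j$} is the set of sites with first coordinate $j$. For adjacent $\alpha,\beta$, put $\omega_j(\alpha,\beta)=1$ if the step from $\alpha$ to $\beta$ moves a particle from layer $j-1$ to layer $j$. Put $\omega_j(\alpha,\beta)=-1$ for the reverse move, and $\omega_j(\alpha,\beta)=0$ in all other cases. The \emph{current} $J_j$ is the matrix with entries $-H(\alpha,\beta)\omega_j(\alpha,\beta)$. It is a signed sum of the hopping terms between the two layers. It is antisymmetric, so $\ip{\psi}{J_j\psi}=0$.

\begin{lemma}\label{lem:lsm}
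If $L_1$ does not divide $N$, then for every $j\ne0$,
$$
E^*(N)-E(N)\le4\pi^2\int_0^\infty\big|\ip{J_0\psi}{e^{-sK}J_j\psi}\big|\,ds.
$$
\end{lemma}

\begin{proof}
For antisymmetric functions on ordered pairs of adjacent configurations, define the inner product
$$
(\omega,\omega')=-\frac12\sum_{\alpha,\beta}H(\alpha,\beta)\psi(\alpha)\psi(\beta)\,\overline{\omega(\alpha,\beta)}\,\omega'(\alpha,\beta).
$$
For a function $F$ on configurations, put $\nabla F(\alpha,\beta)=F(\beta)-F(\alpha)$. Since $K\psi=0$, we have $(\nabla F,\nabla F')=\ip{F\psi}{KF'\psi}$. Also, $(\nabla F,\omega_j)=-\ip{F\psi}{J_j\psi}$.

Decompose $\omega_j=\nabla u_j+\xi_j$, where $\xi_j$ is orthogonal to all gradients and $u_j$ is real with mean zero under $\psi^2$. Then $K(u_j\psi)=-J_j\psi$. Let $N_j$ be the number of particles in layer $j$. As $\omega_j-\omega_{j+1}=\nabla N_j$, all $\xi_j$ are equal to the same $\xi$, and
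$$
u_0-u_1=N_0-N/L_1.
$$
Put $F_j=e^{2\pi iu_j}$. Since $N_0$ is an integer, $F_1=e^{2\pi iN/L_1}F_0$. By translation invariance, $F_0$ and $F_1$ have the same mean. As $N/L_1\notin\Z$, this mean is zero.

So $F_0\psi$ is a unit vector orthogonal to $\psi$. Because $\nabla u_0+\xi$ takes integer values, $|\nabla F_0|\le2\pi|\xi|$. Hence
$$
E^*(N)-E(N)\le(\nabla F_0,\nabla F_0)\le4\pi^2(\xi,\xi).
$$
Finally, $\omega_0$ and $\omega_j$ have disjoint supports, so $(\xi,\xi)=-(\nabla u_0,\nabla u_j)$. This equals $-\ip{J_0\psi}{K^{-1}J_j\psi}$, where $K^{-1}=\int_0^\infty e^{-sK}ds$ on the orthogonal complement of $\psi$ in degree $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\mu$ lie in a plateau, let $L$ be large, and take $j=\lfloor L_1/2\rfloor$. The currents have mean zero. So $\ip{J_0\psi}{e^{-sK}J_j\psi}$ is a signed sum of at most $4V^2$ covariances of two hopping terms, whose space-time distance is at least $\max\{s,L/2-2\}$. These are the quantities bounded in Corollary \ref{cor:cov}, with $p$ and $q$ at equal times. By Theorem \ref{thm:sharp}(i), the integral in Lemma \ref{lem:lsm} is therefore at most $CV^2e^{-cL}$.

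The spectral gap stays bounded away from zero, again by Theorem \ref{thm:sharp}(i). Hence $L_1$ divides $N$ for all large $L$. The same holds for $L_2,\dots,L_d$.

Now take the side lengths to be $d$ distinct primes in $[L,2L]$, which exist for large $L$. Then $V$ divides $N$. The density $\rho(\mu)=\lim N/V$ is a limit of integers, so it is an integer.
\end{proof}

\section{Continuity of the density}\label{sec:cont}
A jump of $\rho$ would mean that $E(N)$ is almost affine over a macroscopic range of $N$. The following strict form of convexity excludes this.

\begin{theorem}\label{thm:strict}
For all $\epsilon,D>0$ there is a $c>0$ such that the following holds for large $L$. If $N_++N_-=M\le DV$ and $N_+-N_-\ge\epsilon V$, then
$$
E(N_+)+E(N_-)\ \ge\ \min_{0\le j\le M}\big(E(j)+E(M-j)\big)+cV.
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Suppose that the one-sided derivatives of $e$ at $\mu$ differ by $2\epsilon>0$. For $\eta\in(0,1]$, let $N_\pm$ be minimizers at the chemical potentials $\mu\pm\eta$. By concavity, $N_+-N_-\ge\epsilon V$ for large $L$. By Proposition \ref{prop:local}(i), $M=N_++N_-\le DV$ with $D$ independent of $\eta$. Comparing $N_+$ and $N_-$ with a minimizer at $\mu$ gives
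$$
E(N_+)+E(N_-)-\mu M\le2Ve_\Lambda(\mu)+\eta(N_+-N_-).
$$
By Theorem \ref{thm:strict}, the left-hand side is at least $2Ve_\Lambda(\mu)+cV$. So $c\le\eta D$, which fails for small $\eta$. Thus $e$ is differentiable, and being concave it has a continuous derivative.
\end{proof}

To prove Theorem \ref{thm:strict} we superimpose two copies of the system. A difference in particle numbers is then carried by curves that run through all of imaginary time, and we show that such curves annihilate each other at a positive rate. The approach is modelled on Sheffield's cluster swapping \cite{Sheffield,CSW}, and the representation on the loop models of \cite{AN,Ueltschi}. In the rest of this section, constants depend only on $d,U,\epsilon$ and $D$.

\subsection{Two copies as a loop model}
Give each of $M$ labelled particles a position $x_i\in\Lambda$ and a colour in $\{+,-\}$. Let $\mathsf T_i$ be the adjacency matrix acting on $x_i$. Let $P_{ij}$ act on the colours of $i$ and $j$ as the orthogonal projection on $|{+-}\rangle+|{-+}\rangle$. Define
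$$
H_2=-\sum_i\mathsf T_i+U\sum_{i<j}\one[x_i=x_j]\,(1-P_{ij}).
$$
On vectors that are symmetric under relabelling, $\one[x_i=x_j]P_{ij}$ acts as the indicator that $i$ and $j$ have the same position and different colours. On these vectors $H_2$ therefore describes two independent copies of \eqref{eq:H}, one for each colour. Let $\one_j$ be the indicator that exactly $j$ particles have colour $+$, and put $Z_j=\ip{\one_j}{e^{-\beta H_2}\one_j}$. Then
\begin{equation}\label{eq:Zj}
\lim_{\beta\to\infty}-\beta^{-1}\log Z_j=E(j)+E(M-j).
\end{equation}

Let $\PP_0$ be the following law on the time interval $[0,\beta]$. The particles start at independent uniform sites and jump independently to each neighbour at rate one. While two particles share a site, \emph{links} between them occur at rate $U$. Let $n_J$ and $n_L$ be the numbers of jumps and links, and put $\tau=\int_0^\beta\sum_{i<j}\one[x_i(t)=x_j(t)]\,dt$.

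At each link, cut both trajectories, join the two earlier ends, and join the two later ends. This produces some number $\ell$ of open or closed curves. Put $w=2^{\ell-n_L}$, and let $\PP$ be the law with density proportional to $w$ with respect to $\PP_0$. Adding a link changes $\ell$ by at most one, so it multiplies $w$ by at least $1/4$.

The Feynman--Kac formula expresses $e^{-\beta H_2}$ as an expectation over these walks of the time-ordered product of the $P_{ij}$ at the links. An entry of $P_{ij}$ is $1/2$ if the two earlier colours differ and the two later colours differ, and it is zero otherwise. So each curve has exactly two admissible colourings: orient it, and use $+$ where it runs forward in time. It follows that
$$
\sum_jZ_j=V^Me^{2dM\beta}\,\EE_0[w].
$$
Let $X_t$ be the number of curves that join time $0$ to time $t$ when the picture is restricted to $[0,t]$. A curve with both ends at time $0$ has different colours at its ends. Hence only configurations with $X_\beta\ge N_+-N_-$ contribute to $Z_{N_+}$, and
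\begin{equation}\label{eq:ratio}
\frac{Z_{N_+}}{\sum_jZ_j}\le\PP(X_\beta\ge\epsilon V).
\end{equation}
We call $Y=n_J+n_L+\tau$ the \emph{activity}. The activity of a shorter time interval is defined in the same way.

\begin{lemma}\label{lem:activity}
There is a constant $C_1$ such that $\PP(Y>C_1V\beta)\le e^{-V\beta}$.
\end{lemma}

\begin{proof}
We have $w\ge2^M4^{-n_L}$ and $\EE_0[n_L]\le UD^2V\beta/2$. By Jensen's inequality, $\EE_0[w]\ge2^Me^{-UD^2V\beta}$. Next, the Feynman--Kac formula gives
$$
V^Me^{2dM\beta}\,\EE_0\big[w\,2^{n_J}(3/2)^{n_L}e^{U\tau/4}\big]=\ip{\one}{e^{-\beta H_2'}\one},
$$
where $\one=\sum_j\one_j$ and
$$
H_2'=-2\sum_i\mathsf T_i+U\sum_{i<j}\one[x_i=x_j]\big(\tfrac34-\tfrac32P_{ij}\big).
$$
On symmetric vectors, a site with $m_+$ and $m_-$ particles of the two colours, and $m=m_++m_-$, contributes $U(\frac38m(m-1)-\frac32m_+m_-)\ge-Um$. So $H_2'\ge-(4d+U)M$ on these vectors. Since $\ip{\one}{\one}=(2V)^M$, we obtain $\EE[2^{n_J}(3/2)^{n_L}e^{U\tau/4}]\le e^{CV\beta}$ under $\PP$. Markov's inequality completes the proof.
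\end{proof}

\subsection{Annihilation of long curves}
A particle is \emph{marked at time $t$} if it is the end of one of the $X_t$ curves that come from time $0$. The function $X_t$ is non-increasing. It drops by two whenever two currently marked particles are linked.

For $\theta>0$, call $[t,t+\theta]$ a \emph{slab}. It is \emph{quiet} if its activity is at most $4C_1\theta V$. Let $\mathcal B_t$ be the event that this slab is quiet and $X_{t+\theta}=X_t\ge\epsilon V$.

\begin{lemma}\label{lem:slab}
There are $\theta,c_1>0$ such that, for large $L$, every slab in $[0,\beta]$ and every event $\mathcal A$ determined by the configuration up to time $t$ satisfy $\PP(\mathcal A\cap\mathcal B_t)\le e^{-c_1V}\PP(\mathcal A)$.
\end{lemma}

\begin{proof}
Partition $\Lambda$ into boxes with side lengths between $r$ and $2r$, and consider a configuration in $\mathcal B_t$. Marks refer to time $t$. A box is \emph{disturbed} if, during the slab, a jump starts or ends in it or a link occurs in it. A box is \emph{suitable} if it is undisturbed and holds at most $b$ particles, of which at least two are marked. The constants $r$ and $b$ are chosen below.

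We first show that many boxes are suitable. Call a particle \emph{still} if it does not jump during the slab. Let $m_x$ and $m_B$ count the still particles on a site $x$ and in a box $B$. Since the slab is quiet, $\theta\sum_x\binom{m_x}2\le4C_1\theta V$. Hence
$$
\sum_Bm_B^2\le C_2V,\qquad\text{where } C_2=(2r)^d(8C_1+D).
$$
A marked particle outside the suitable boxes belongs to one of four groups.
\begin{itemize}
\item Particles that are not still. There are at most $4C_1\theta V$.
\item Still particles in disturbed boxes. There are at most $8C_1\theta V$ such boxes, so by Cauchy--Schwarz there are at most $\sqrt{8C_1C_2\theta}\,V$ such particles.
\item Still particles in boxes with $m_B>b$. There are at most $C_2V/b$.
\item Particles that are the only marked one in their box. There are at most $V/r^d$.
\end{itemize}
Choose $r$, then $b$, then $\theta$, so that each bound is at most $\epsilon V/8$. Then at least $\epsilon V/(2b)$ boxes are suitable.

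In each suitable box, choose by a fixed rule two marked particles $i,j$ and a path in the box from $i$ to $j$, of length $k\le2dr$. To \emph{modify} the box, let $i$ walk along this path in the first third of the slab, insert a link between $i$ and $j$ in the middle third, and let $i$ walk back in the last third.

With respect to Lebesgue measure on the times of the jumps and links, $\PP$ has density proportional to $wU^{n_L}e^{-U\tau}$. A modification adds one link and increases $\tau$ by at most $b\theta$. After integration over the new times, it therefore multiplies the weight by at least
$$
\gamma=\min_{0\le k\le2dr}\ \frac{U\theta}{12}\,e^{-Ub\theta}\Big(\frac{(\theta/3)^k}{k!}\Big)^2>0.
$$

For every configuration in $\mathcal A\cap\mathcal B_t$, we may modify any set $\mathcal S$ of suitable boxes. The result lies in $\mathcal A$, and it determines both $\mathcal S$ and the original configuration. Indeed, $\mathcal S$ consists of the boxes in which, during the slab, two marked particles have their first link after time $t$ with each other. The original configuration has no such link, because $X_{t+\theta}=X_t$. It is recovered by erasing the jumps and links of the slab in these boxes. Summing over $\mathcal S$ gives
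$$
(1+\gamma)^{\epsilon V/(2b)}\,\PP(\mathcal A\cap\mathcal B_t)\le\PP(\mathcal A),
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
Take $\beta=m\theta$ with an even integer $m\ge2M$, and divide $[0,\beta]$ into $m$ slabs. If $Y\le C_1V\beta$, then at least $3m/4$ slabs are quiet. The function $X_t$ drops in at most $M/2\le m/4$ slabs. So if also $X_\beta\ge\epsilon V$, then $\mathcal B_t$ occurs for at least $m/2$ slabs.

We take a union bound over the choice of these slabs and apply Lemma \ref{lem:slab} to them in turn. With Lemma \ref{lem:activity}, this gives
$$
\PP(X_\beta\ge\epsilon V)\le e^{-V\beta}+2^me^{-c_1Vm/2}\le2e^{-cV\beta}
$$
for large $L$. Insert this in \eqref{eq:ratio}, let $m\to\infty$ with $\Lambda$ fixed, and use \eqref{eq:Zj}.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}
Here we prove Proposition \ref{prop:local}. All vectors below are polynomials, and $K$ preserves the degree, so no questions about domains arise.

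\subsection{Moment bounds: parts (i) and (ii)}\label{app:moments}
We first show that
\begin{equation}\label{eq:form}
n_x\le K+C.
\end{equation}
The interaction grows quadratically with the particle number, so $K'=K-n_x$ has a lowest eigenvalue $\lambda$. Let $\varphi$ be a normalized eigenvector for $\lambda$. For every site $y$,
$$
0\le\ip{a_y\varphi}{(K'-\lambda)a_y\varphi}=\ip{\varphi}{a_y^\dagger[K',a_y]\varphi}.
$$
Evaluating the commutator gives
$$
U\ip{\varphi}{n_y(n_y-1)\varphi}\le(|\mu|+1)\ip{\varphi}{n_y\varphi}+\sum_{y'\sim y}\big|\ip{a_y\varphi}{a_{y'}\varphi}\big|.
$$
Choose $y$ to maximize $\nu=\ip{\varphi}{n_y\varphi}$. By Cauchy--Schwarz, $U(\nu^2-\nu)\le(|\mu|+1+2d)\nu$, so $\nu\le C$. The same density bound holds for ground states of $K$. Since $K\ge0$, we get $\lambda\ge-\nu$, which is \eqref{eq:form}.

For any vector $\varphi$ and $j\in\frac12\Z_{\ge0}$, put $M_j(\varphi)=\max_x\|(1+n_x)^j\varphi\|$. We claim that
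\begin{equation}\label{eq:elliptic}
M_j(\varphi)\le C_j\|(1+K)^{2j}\varphi\|.
\end{equation}
This is clear for $j=0$. With $W=(1+n_x)^j$, inequality \eqref{eq:form} gives
$$
\|(1+n_x)^{j+1/2}\varphi\|^2\le\ip{W\varphi}{(K+C)W\varphi}=\mathrm{Re}\,\ip{W\varphi}{W(K+C)\varphi}+\tfrac12\ip{\varphi}{[W,[K,W]]\varphi}.
$$
The double commutator vanishes for $j=0$. For $j\ge1/2$ it involves only hops between $x$ and a neighbour $y$. In the orthonormal basis, its entries at a configuration $\alpha$ are at most $C_j(1+\max\{\alpha_x,\alpha_y\})^{2j}$ in absolute value. Hence
$$
M_{j+1/2}(\varphi)^2\le M_j(\varphi)M_j((K+C)\varphi)+C_jM_j(\varphi)^2,
$$
and \eqref{eq:elliptic} follows by induction.

In particular, $M_j(\psi)\le C_j$. Since $K\psi=0$, the vector $K^ka_x^\#\psi$ is the $k$-fold commutator of $K$ with $a_x^\#$, applied to $\psi$. This commutator is a polynomial in the creation and annihilation operators of $B_k(x)$, with degree and coefficients bounded by $C_k$. This proves (i).

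For (ii), write $KA\psi=[K,A]\psi$. Only the $O(r^d)$ on-site and hopping terms $h$ that meet $B_r(x)$ contribute. For each of them $\|Ah\psi\|\le C\|A\|$. Also $\|hA\psi\|\le Cr\|A\|$, because the occupation numbers of $A\psi$ in the ball are at most $\lceil\sqrt r\rceil$, and any factor of $h$ outside the ball commutes with $A$.

\subsection{Local approximation: part (iii)}
As in \cite{KS}, we truncate the occupation numbers and then apply a Lieb--Robinson bound. We use the latter in the following form \cite[Theorem 2.1]{NRSS}. Consider a Hamiltonian on a box of $\Z^d$ with arbitrary self-adjoint on-site terms and nearest-neighbour terms of norm at most $J$. Then bounded operators $O,O'$ on two sites at distance $r$ satisfy
\begin{equation}\label{eq:LR}
\|[O_t,O']\|\le C\|O\|\|O'\|e^{CJ|t|-r}.
\end{equation}
Here $O_t$ is the Heisenberg evolution of $O$, and $C$ depends only on $d$.

Put $m=\lceil\sqrt r\rceil$ and let $|t|\le r^{1/4}$. Call a quantity \emph{negligible} if its norm is at most $C_kr^{-k}$ for every $k$. Let $Q$ project on the configurations with at most $m$ particles on each site of $B_{r+1}(x)$. Put $\tilde K=QKQ$ and $\tilde a^\#=Qa_x^\#Q$.

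Let $\varphi_0$ be $\psi$ or $a_x^\#\psi$, and put $\varphi_t=e^{itK}\varphi_0$. By (i) and \eqref{eq:elliptic}, $M_j(\varphi_t)\le C_j$ for all $t$. So $(1-Q)\varphi_t$ is negligible, by Markov's inequality and a union bound over the sites. The operator $QK(1-Q)$ involves $O(r^d)$ hopping terms, and
$$
\|a_u^\dagger a_v(1-Q)\varphi_t\|^2\le\|(1-Q)\varphi_t\|\,\|(1+n_u)(1+n_v)\varphi_t\|.
$$
So $QK(1-Q)\varphi_t$ is negligible as well. Since
$$
\frac d{dt}Q\varphi_t=i\tilde KQ\varphi_t+iQK(1-Q)\varphi_t,
$$
Duhamel's formula shows that $e^{it\tilde K}Q\varphi_0-\varphi_t$ is negligible. We apply this first to $\psi$ and then to $a_x^\#\psi$, using $\|Qa_x^\#\|\le\sqrt{m+1}$. It follows that
\begin{equation}\label{eq:trunc}
e^{it\tilde K}\tilde a^\#e^{-it\tilde K}\psi-e^{itK}a_x^\#\psi\quad\text{is negligible.}
\end{equation}

On the range of $Q$, write $\tilde K=K_{\rm in}+K_\partial+K_{\rm out}$. These are the truncated terms inside $B_r(x)$, across its boundary, and outside it. The hopping terms of $K_{\rm in}$ and $K_\partial$ have norm $O(m)$. Define
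$$
A_t=e^{itK_{\rm in}}Q_ra_x^\dagger Q_re^{-itK_{\rm in}},
$$
where $K_{\rm in}$ is regarded as an operator on the sites of $B_r(x)$. Then $A_t$ is $r$-local, adds one particle and has norm at most $\sqrt m$. It commutes with $K_{\rm out}$. By Duhamel's formula and \eqref{eq:LR}, on the range of $Q$ we have
$$
\|e^{it\tilde K}\tilde a^\dagger e^{-it\tilde K}-A_t\|\le\int_{|s|\le|t|}\|[K_\partial,A_s]\|\,ds\le Cr^{d+1}e^{Cr^{3/4}-r}.
$$
With \eqref{eq:trunc}, this shows that $A_t\psi-e^{itK}a_x^\dagger\psi$ and $A_t^\dagger\psi-e^{itK}a_x\psi$ are negligible.

Finally, write $f(\lambda)=\int\hat f(t)e^{it\lambda}dt$ and set
$$
A_f=\int_{|t|\le r^{1/4}}\hat f(t)A_t\,dt.
$$
Since $f$ is real, $\int\overline{\hat f(t)}e^{it\lambda}dt=f(-\lambda)$. Moreover, $\int(1+|t|)^{4k}|\hat f(t)|\,dt\le C_k\|f\|_{(k)}$. This gives the bound on $\|A_f\|$. It also shows that the omitted times $|t|>r^{1/4}$ contribute at most $C_kr^{-k}\|f\|_{(k)}$ to $f(K)a_x^\dagger\psi$ and to $f(-K)a_x\psi$. This proves (iii).
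\end{document}
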